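\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\E}{\mathop{\mathsf E}}
\newcommand{\Pp}{\mathsf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ONE}{\mathbf{1}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\bpf}[1][Proof]{{\noindent {\sc #1: }}}
\newcommand{\epf}{{{\hspace{4 ex} $\Box$ \smallskip}}}

\title{Localization and Uniqueness of Gibbs Measures for One-Dimensional Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider a chain of spins coupled at all distances by independent centered random variables. Their standard deviations are bounded by a nonincreasing summable function of the distance, for example by $|i-j|^{-\alpha}$ with $\alpha>1$.

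We prove two results on the influence of boundary conditions, which are allowed to depend on the couplings. First, with probability 1, the Gibbs measure is unique at all temperatures and external fields simultaneously. Uniqueness was known for $\alpha>3/2$ and is known to fail for $1/2<\alpha\le1$. Secondly, for power-law couplings with finite fourth moments, the influence of the worst boundary condition decays as a power of the volume. The proofs combine a projective contraction with a localization estimate for the energy across the boundary of an interval.
\end{abstract}

\section{Introduction}

This note is concerned with the absence of phase transitions in one-dimensional spin glasses with long-range interaction. A configuration is a sequence $\sigma=(\sigma_i)_{i\in\Z}$ with values in a compact subset $\Sigma$ of the unit ball of $\R^p$, equipped with a Borel probability measure $\chi$. Its formal weight with respect to $\chi^{\otimes\Z}$ is
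\begin{equation}
\label{eq:weight}
\exp\Big(\beta\sum_{i<j}K_{ij}\,\sigma_i\cdot\sigma_j+\sum_i h\cdot\sigma_i\Big).
\end{equation}
Here $\beta\ge0$ is the inverse temperature, $h\in\R^p$ is the external field, and the couplings $K_{ij}=K_{ji}$, $i<j$, are independent random variables on a probability space $(\Omega,\Fc,\Pp)$. The Ising, Potts and $O(p)$ models have this form. The main example is the Ising spin glass, $\Sigma=\{-1,1\}$, with
\begin{equation}
\label{eq:example}
K_{ij}=\frac{Z_{ij}}{|i-j|^{\alpha}},
\end{equation}
where the $Z_{ij}$ are i.i.d.\ with mean 0 and variance 1.

For nonrandom couplings $|i-j|^{-\alpha}$, the Gibbs measure is unique if $\alpha>2$, see~\cite{Ruelle}, and there is a phase transition if $1<\alpha<2$, see~\cite{Dyson}. Random signs make the interaction effectively weaker. Khanin~\cite{Khanin} proved a.s.\ uniqueness for the model~\eqref{eq:example} with light-tailed $Z_{ij}$ when $\alpha>3/2$, and smoothness of the free energy in that range was proven in~\cite{COT}. Kotliar, Anderson and Stein~\cite{KAS} predicted that there is no transition for any $\alpha>1$.

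The prediction was confirmed in a weak sense. After the work~\cite{EH} on the absence of symmetry breaking, Campanino, Olivieri and van Enter~\cite{COE} showed that for $\alpha>1$ boundary conditions chosen \emph{independently of the couplings} lead to the same limit. Such a statement does not imply that the Gibbs measure is unique, and the distinction is a real one. For $1/2<\alpha\le1$, weak uniqueness holds at high temperatures~\cite{FZ}, while Gandolfi, Newman and Stein~\cite{GNS} used coupling-dependent boundary conditions to construct uncountably many Gibbs states at every temperature. To our knowledge, it has remained open whether the Gibbs measure is unique in the intermediate range $1<\alpha\le 3/2$. We show that it is.

Our approach follows the scheme that Bakhtin and Khanin~\cite{BK} used for directed polymers. They split the evolution into a truncated part, which is a contraction in the Hilbert projective metric, and a remainder. A localization estimate of energy--entropy type controls the remainder, and the truncation scale is chosen so that the contraction prevails. In~\cite{BK} the obstacle is the non-compactness of the spin space. Here the spin space is compact, and the obstacle is that the energy across a cut is unbounded. At scale $n$ its typical value is of order 1, but for $\alpha<3/2$ there are configurations, adapted to the couplings, for which it is of order $n^{3/2-\alpha}$. We have to show that no boundary condition can force such configurations far from the boundary.

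The new step is a localization estimate that improves itself across scales. The relative entropy of the spins in an interval with respect to the free measure is bounded by the energy across the boundary of the interval. That energy, in turn, is bounded by the \emph{square roots} of the entropies of larger intervals. The resulting system of inequalities can be closed when the interaction is summable.

We also use several ideas of other authors. Removing a set of couplings by Jensen's inequality and then averaging over them is a standard device in this subject, see~\cite{EH,COE,FZ}. Relative entropy bounds were applied to uniqueness in~\cite{BLP}. Exchanging parts of two independent configurations is the basis of the disagreement method of~\cite{vdB}. The exponential inequality that lets us assume only two moments is of the self-normalized type studied in~\cite{Delyon}.

The rest of this section contains the precise setting and the two theorems. Section~\ref{sec:loc} is devoted to the localization lemma. We derive uniqueness from it in Section~\ref{sec:uniq} and the rate of memory loss in Section~\ref{sec:rate}. The proofs of the technical lemmas are collected in Section~\ref{sec:aux}.

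\subsection{Uniqueness of the Gibbs measure}

We assume that there is a sequence $(c_d)_{d\in\N}$ such that
\begin{align}
\label{eq:cond1}
&\E K_{ij}=0,\qquad \E K_{ij}^2\le c_{|i-j|}^2,\\
\label{eq:cond2}
&c_1\ge c_2\ge\ldots\ge0,\qquad \sum_{d=1}^\infty c_d<\infty .
\end{align}
The couplings need not be identically distributed. These conditions imply that, with probability 1, $\sum_j|K_{ij}|<\infty$ for all $i$. We always work on this event.

We write $\theta=(\beta,h)$ and $\Lambda_\ell=[-\ell,\ell]\cap\Z$, and we let $\Fc_\ell$ be the $\sigma$-algebra generated by the spins in $\Lambda_\ell$. For $N\in\N$ and $\tau\in\Sigma^\Z$, let $\mu_N^{\theta,\tau}$ be the probability measure on $\Sigma^\Z$ under which $\sigma=\tau$ outside $\Lambda_N$, and the spins in $\Lambda_N$ have density with respect to $\chi^{\otimes\Lambda_N}$ proportional to
\[
\exp\Big(\beta\sum_{i<j:\ \{i,j\}\cap\Lambda_N\ne\emptyset}K_{ij}\,\sigma_i\cdot\sigma_j+\sum_{i\in\Lambda_N}h\cdot\sigma_i\Big).
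\]
A probability measure on $\Sigma^\Z$ is a \emph{Gibbs measure} for $\theta$ if, for every $N$, its conditional distribution given that $\sigma=\tau$ outside $\Lambda_N$ is $\mu_N^{\theta,\tau}$. The density above is continuous in $\tau$, so Gibbs measures exist by compactness.

For $B>0$, let $\Theta_B=\{\theta:\ 0\le\beta\le B,\ |h|\le B\}$. We measure the influence of the boundary by the random variable
\[
\Delta_B(\ell,N)=\sup_{\theta\in\Theta_B}\ \sup_{\tau,\tau'}\ \sup_{A\in\Fc_\ell}
\big|\mu_N^{\theta,\tau}(A)-\mu_N^{\theta,\tau'}(A)\big|,\qquad \ell\le N.
\]
The suprema are taken after the couplings have been sampled. The quantity $\Delta_B(\ell,N)$ is nondecreasing in $\ell$. It is nonincreasing in $N$, since for $N'>N$ the measure $\mu_{N'}^{\theta,\tau}$ is a mixture of measures $\mu_N^{\theta,\tau'}$.

\begin{theorem}\label{th:uniq}
Under conditions \eqref{eq:cond1} and \eqref{eq:cond2}, there is an event of probability 1 on which the following statements hold:
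\begin{enumerate}
\item For all $B$ and $\ell$, $\displaystyle\lim_{N\to\infty}\Delta_B(\ell,N)=0$.
\item For every $\beta\ge0$ and every $h\in\R^p$, there is exactly one Gibbs measure.
\end{enumerate}
In particular, this applies to the model~\eqref{eq:example} for every $\alpha>1$.
\end{theorem}

We prove this theorem in Section~\ref{sec:uniq}.

\begin{remark}
The summability in \eqref{eq:cond2} cannot be weakened. Consider the Ising model with $h=0$ and $K_{ij}=c_{|i-j|}Z_{ij}$, where the $Z_{ij}$ are as in \eqref{eq:example} and $\sum c_d^2<\infty$. It is proven in~\cite{GNS} that if $\sum c_d=\infty$, then a.s.\ there are uncountably many ground states, each of which gives rise, at every temperature, to a Gibbs state supported on its finite modifications. Thus, for nonincreasing square summable $(c_d)$, the condition $\sum c_d<\infty$ is necessary and sufficient for uniqueness. This result is not used in our proofs.
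\end{remark}

\begin{remark}
The exceptional set of couplings does not depend on $\theta$. So there are no sample-dependent temperatures or fields at which phases coexist.
\end{remark}

\subsection{Loss of memory}

For power-law couplings, the convergence in Theorem~\ref{th:uniq} has a polynomial rate.

\begin{theorem}\label{th:rate}
Let $\alpha>1$. Suppose that $\E K_{ij}=0$ and $\E K_{ij}^4\le|i-j|^{-4\alpha}$ for all $i<j$. Set
\[
a=\min\{\alpha-1,1/2\},\qquad \delta=a^2/5.
\]
Then, with probability 1, for every $B$ and all sufficiently large $N$,
\[
\Delta_B(N^\delta,N)\le N^{-\delta}.
\]
\end{theorem}

The proof is in Section~\ref{sec:rate}.

\begin{remark}
A constant factor in the moment bound can be absorbed into $\beta$. We do not claim that the exponent $\delta$ is optimal.
\end{remark}

\section{Main localization lemma: the boundary energy vs.\ entropy}\label{sec:loc}

From now on, $B$ is fixed. The letter $C$ denotes finite constants that depend only on $B$, $p$ and $(c_d)$ and may change from line to line. Replacing $c_d$ by $c_d+d^{-2}$ if necessary, we assume that $c_d\ge d^{-2}$. Unless stated otherwise, the scales $m,n,r,M,N$ belong to $\D=\{2,4,8,\ldots\}$, and sums over them run over $\D$. We write $\mu(f)$ for $\int f\,d\mu$.

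Let $R_M=\Lambda_M\setminus\Lambda_{M/2}$, and define
\[
\eps_M=Mc_{M/4}\quad(M\ge4),\qquad \eta_N=\frac1N\sum_{d=1}^\infty\min\{d,N\}\,c_d .
\]
Condition \eqref{eq:cond2} implies
\begin{equation}
\label{eq:summable}
\sum_{M\ge4}\eps_M<\infty,\qquad \lim_{N\to\infty}\eta_N=0,\qquad \sum_{d=1}^\infty d\,c_d^2<\infty .
\end{equation}
The first relation is Cauchy's condensation test, the second is dominated convergence, and the third holds because $d\,c_d$ is bounded.

We need three elementary bounds:
\begin{align}
\label{eq:cut}
\sum_{i\in\Lambda_k,\ j\notin\Lambda_k}c_{|i-j|}^2&\le C, && k\in\N,\\
\label{eq:ring}
\sum_{i\in\Lambda_n,\ j\in R_M}c_{|i-j|}^2&\le 3\,\frac nM\,\eps_M^2, && M\ge4n,\\
\label{eq:outer}
\E\sum_{i\in\Lambda_n,\ j\notin\Lambda_N}|K_{ij}|&\le Cn\eta_N, && n\le N.
\end{align}
At most $2\min\{d,2k+1\}$ pairs at distance $d$ join $\Lambda_k$ to its complement. This gives \eqref{eq:cut}, and also \eqref{eq:outer} for $n=N$. For $n\le N/2$, the left side of \eqref{eq:outer} is at most $2(2n+1)\sum_{d>N/2}c_d\le Cn\eta_N$. In \eqref{eq:ring} there are $(2n+1)M$ pairs, all at distance at least $M/4$.

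Let $\nu_n=\nu_n^\theta$ be the \emph{free measure} on $\Sigma^{\Lambda_n}$. It is defined by the weight \eqref{eq:weight} with all indices restricted to $\Lambda_n$. Let $\Ent(\cdot\,|\,\cdot)$ denote the relative entropy. For a fixed $N$ and $n\le N$, we set
\[
H_n=\E\sup_{\theta\in\Theta_B,\ \tau}\Ent\big(\mu_N^{\theta,\tau}|_{\Lambda_n}\ \big|\ \nu_n^\theta\big),
\]
where $\mu|_{\Lambda_n}$ is the marginal of $\mu$ on $\Lambda_n$. Every supremum over $\theta$, $\tau$, $\tau'$ under an expectation in this note is a supremum of a continuous function on a compact metric space, so it is measurable.

\begin{lemma}\label{lm:main}
There is a constant $C$ such that for all $n\le N$ in $\D$,
\[
H_n\le C(\ln n+n\eta_N).
\]
\end{lemma}

We prepare for the proof with three lemmas. The first one bounds the entropy by the boundary energy. Let $\bar\sigma_i=\nu_n(\sigma_i)$ for $i\in\Lambda_n$, and
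\[
W_n=\sum_{i\in\Lambda_n,\ j\notin\Lambda_n}K_{ij}\,(\sigma_i-\bar\sigma_i)\cdot\sigma_j .
\]

\begin{lemma}\label{lm:entropy_by_energy}
If $n\le N$ and $\mu=\mu_N^{\theta,\tau}$, then $\Ent(\mu|_{\Lambda_n}\,|\,\nu_n)\le\beta\mu(W_n)$. In particular, $H_n<\infty$.
\end{lemma}

\bpf Given the spins outside $\Lambda_n$, the spins in $\Lambda_n$ have density $e^{\beta W_n}/\nu_n(e^{\beta W_n})$ with respect to $\nu_n$. Since $\nu_n(W_n)=0$, the denominator is at least 1. So the relative entropy of the conditional distribution is at most the conditional expectation of $\beta W_n$. The first claim follows by convexity of the relative entropy. The second follows from \eqref{eq:outer} with $N=n$.\epf

To go in the opposite direction, we need a class of energy-like functions of two configurations $\sigma,\sigma'\in\Sigma^{\Lambda_M}$. A \emph{bond} is a pair $b=\{i,j\}$ of distinct sites, and we write $K_b=K_{ij}$ and $c_b=c_{|i-j|}$. Let
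\[
L_M=|\Lambda_M|+\sum_{b\subset\Lambda_M}|K_b| .
\]
Then $\E L_M^2\le CM^2$ by Minkowski's inequality. The exponent in the definition of $\nu_M^\theta$ is $L_M$-Lipschitz in $\theta$.

Let $\Bc$ be a nonempty nonrandom set of bonds in $\Lambda_M$, and let $q\ge0$. We call $F$ an \emph{$(M,\Bc,q)$-test} if
\[
F=\max_{t\in\Tc}\sum_{b\in\Bc}K_b\,f_b^t(\theta,\sigma,\sigma'),
\]
where $\Tc$ is a nonrandom set of at most $2^q$ elements, and the functions $f_b^t$ satisfy the following conditions:
\begin{enumerate}
\item they are continuous and bounded by 4 in absolute value;
\item they may depend on the couplings outside $\Bc$, but not on those in $\Bc$;
\item they are $L_M$-Lipschitz in $\theta\in\Theta_B$.
\end{enumerate}
With a test we associate the quantities
\[
v=\sum_{b\in\Bc}c_b^2,\qquad V=\sum_{b\in\Bc}K_b^2,
\]
so that $\E V\le v$.

\begin{lemma}\label{lm:decoupling}
For every $(M,\Bc,q)$-test $F$ and every $\lambda\ge1$, there is a random variable $\Xi\ge0$ with $\E\Xi\le C\ln(\lambda M)$ such that for all $\theta\in\Theta_B$,
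\[
\ln\nu_M^{\otimes2}\big(e^{\lambda F}\big)\le q+C\lambda^2(V+v)+\Xi .
\]
\end{lemma}

This lemma is proven in Section~\ref{sec:aux}. It concerns the free measure only. To pass to arbitrary boundary conditions, we use the entropy inequality
\begin{equation}
\label{eq:entropy_inequality}
\pi(G)\le\Ent(\pi\,|\,\pi_0)+\ln\pi_0(e^G),
\end{equation}
valid for all probability measures $\pi,\pi_0$ and bounded measurable $G$. In what follows,
\[
\pi=\mu_N^{\theta,\tau}\otimes\mu_N^{\theta,\tau'},
\]
and $\sup$ without subscripts is taken over $\theta\in\Theta_B$, $\tau$ and $\tau'$.

\begin{lemma}\label{lm:energy_by_entropy}
If $M\le N$ and $F$ is an $(M,\Bc,q)$-test, then
\[
\E\sup\pi(F)\le C\sqrt{v\,(v+q+\ln M+H_M)} .
\]
\end{lemma}

\bpf For each realization of the couplings, we apply \eqref{eq:entropy_inequality} to the marginal of $\pi$ on $\Lambda_M$, with $\pi_0=\nu_M^{\otimes2}$ and $G=\lambda F$. Relative entropy is additive for product measures. Taking the supremum and then the expectation, we get from Lemma~\ref{lm:decoupling}
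\[
\lambda\E\sup\pi(F)\le 2H_M+q+C\lambda^2v+C\ln(\lambda M),\qquad\lambda\ge1.
\]
Let $y=v+q+\ln M+H_M$ and $\lambda=\sqrt{y/v}$. Since $v\ge(2M)^{-4}$, we have $\ln\lambda\le Cy$. So the right side is at most $Cy$, and it remains to divide by~$\lambda$.\epf

\bpf[Proof of Lemma~\ref{lm:main}] For $2n\le M\le N$, let
\[
W_{n,M}=\sum_{i\in\Lambda_n,\ j\in R_M}K_{ij}\,(\sigma_i-\bar\sigma_i)\cdot\sigma_j .
\]
This is a test in $\Lambda_M$ with $q=0$. Indeed, $\bar\sigma_i$ depends only on the couplings inside $\Lambda_n$. For fixed $\sigma_j$, a directional derivative of $\bar\sigma_i\cdot\sigma_j$ in $\theta$ is the covariance of two functions bounded by 1 and $L_n$, so it is at most $L_M$ in absolute value.

Put $w_{n,2n}=1$, and $w_{n,M}=\eps_M$ for $M\ge4n$. By \eqref{eq:cut} and \eqref{eq:ring}, the quantity $v$ for this test is at most $C(n/M)w_{n,M}^2\le C$. By \eqref{eq:summable}, $\sum_Mw_{n,M}\le C$. The difference $W_n-\sum_{M=2n}^NW_{n,M}$ consists of terms with $j\notin\Lambda_N$, which are controlled by \eqref{eq:outer}. Therefore, Lemmas~\ref{lm:entropy_by_energy} and~\ref{lm:energy_by_entropy} give
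\begin{equation}
\label{eq:system}
H_n\le C\sum_{2n\le M\le N}w_{n,M}\sqrt{\frac nM\,(H_M+\ln M)}+Cn\eta_N,\qquad n\le N.
\end{equation}
For $n=N$ the sum is empty.

Let $u(n)=\ln n+n\eta_N$. Then $u(n)\ge\ln2$, and $u(n)/n$ is nonincreasing on $\D$. The number
\[
Q=\max_{n\le N}\frac{H_n+\ln n}{u(n)}
\]
is finite by Lemma~\ref{lm:entropy_by_energy}. For $n\le M\le N$,
\[
\frac nM\,(H_M+\ln M)\le Q\,\frac nM\,u(M)\le Q\,u(n).
\]
Substituting this into \eqref{eq:system}, we obtain $H_n+\ln n\le C\sqrt{Q\,u(n)}+Cu(n)$. We divide by $u(n)$ and maximize over $n$ to get $Q\le C\sqrt Q+C$. Hence $Q$ is bounded by a constant that does not depend on $N$.\epf

\section{Proof of Theorem~\ref{th:uniq}}\label{sec:uniq}

The plan is to separate $\Lambda_r$ from the boundary by $m$ cuts and to truncate the interaction so that only neighboring blocks interact. The truncated system loses memory by a contraction at each cut. Lemma~\ref{lm:main} will show that on average these contractions are not too weak, and that the discarded interaction is small.

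Throughout this section, $r,m,N\in\D$ and $n=mr$ satisfy
\begin{equation}
\label{eq:scales}
m\ge\ln n,\qquad 2n\le N,\qquad n\eta_N\le1 .
\end{equation}
The blocks are
\[
S_0=\Lambda_r,\qquad S_k=\Lambda_{(k+1)r}\setminus\Lambda_{kr}\quad(1\le k<m),\qquad S_m=\Lambda_{2n}\setminus\Lambda_n .
\]
For two configurations $\sigma,\sigma'$ and disjoint sets $S,S'$, one of them finite, let
\[
D(S,S')=\sum_{i\in S,\ j\in S'}K_{ij}\,(\sigma_i-\sigma_i')\cdot(\sigma_j-\sigma_j'),
\]
and put $D_k=D(S_k,S_{k+1})$. The number $\beta D(S,S')$ is the logarithm of the cross-ratio of the Boltzmann kernel between $S$ and $S'$, evaluated at $\sigma$ and $\sigma'$.

For $t=(t_0,\ldots,t_{m-1})\in\{-1,1\}^m$, with the convention $t_m=1$, we define
\begin{equation}
\label{eq:Gamma}
\Gamma_t=\sum_{\substack{0\le k<l\le m\\ l\ge k+2}}t_kt_l\,D(S_k,S_l)+\sum_{k=0}^{m-1}t_k\,D(S_k,\Lambda_{2n}^c).
\end{equation}
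The contraction factor and the remainder are
\[
\kappa=\prod_{k=0}^{m-1}\tanh\frac{\beta|D_k|}2,\qquad \Gamma=\max_t|\Gamma_t| .
\]

\begin{lemma}\label{lm:contraction}
For all $\theta,\tau,\tau'$ and all $A\in\Fc_r$,
\[
\big|\mu_N^{\theta,\tau}(A)-\mu_N^{\theta,\tau'}(A)\big|\le\pi(\kappa)+\frac\beta2\,\pi(\Gamma).
\]
\end{lemma}

The $k$-th factor in $\kappa$ is Birkhoff's contraction coefficient in the Hilbert metric, see~\cite[Chapter 3]{Seneta}, for the $2\times2$ matrix with entries $e^{\pm\beta D_k/2}$. So only the cross-ratios that actually occur under $\pi$ enter the estimate. This is what allows us to use localization.

Let
\[
V_*=\sum_{k=0}^{m-1}\ \sum_{i\in S_k,\ j\in S_{k+1}}K_{ij}^2,\qquad
\zeta_r=\sum_{M\ge4r}\Big(\frac rM\Big)^{1/4}\eps_M .
\]
By \eqref{eq:cut}, $\E V_*\le Cm$.

\begin{lemma}\label{lm:coefficient}
Under \eqref{eq:scales},
\[
\E\sup\pi(\kappa)\le\E\exp\big(-me^{-C(1+V_*/m)}\big)+C\,\frac{\ln n}m .
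\]
\end{lemma}

\begin{lemma}\label{lm:remainder}
Under \eqref{eq:scales},
\[
\E\sup\pi(\Gamma)\le C\big(m\zeta_r+\sqrt{n\eta_N}\big).
\]
\end{lemma}

Lemmas~\ref{lm:contraction}--\ref{lm:remainder} are proven in Section~\ref{sec:aux}. Together they give our basic estimate: under \eqref{eq:scales},
\begin{equation}
\label{eq:basic}
\E\Delta_B(r,N)\le\E\exp\big(-me^{-C(1+V_*/m)}\big)+C\Big(\frac{\ln n}m+m\zeta_r+\sqrt{n\eta_N}\Big).
\end{equation}

\bpf[Proof of Theorem~\ref{th:uniq}] We have to choose $m$ much larger than $\ln r$ and much smaller than $1/\zeta_r$. By \eqref{eq:summable},
\[
\sum_{r\in\D}\zeta_r=\sum_{M\ge 8}\eps_M\sum_{r\le M/4}\Big(\frac rM\Big)^{1/4}<\infty,
\]
while $\sum_{r\in\D}1/\ln r=\infty$. So there is a sequence of values $r\to\infty$ along which $\xi_r=\zeta_r\ln r\to0$. For these $r$, let $m$ be the largest element of $\D$ not exceeding $\min\{r,\xi_r^{-1/2}\ln r\}$. Since $\ln n\le2\ln r$, along this sequence
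\[
m\to\infty,\qquad \frac{\ln n}m\to0,\qquad m\zeta_r\to0 .
\]
The expectations of $V_*/m$ are bounded, so by Markov's inequality the first term on the right side of \eqref{eq:basic} also tends to 0.

Fix $\ell$ and a large $r\ge\ell$ from the sequence. Conditions \eqref{eq:scales} hold for all large $N$, and $n\eta_N\to0$ as $N\to\infty$. We let $N\to\infty$ in \eqref{eq:basic} and then let $r\to\infty$ along the sequence. The monotonicity of $\Delta_B$ yields
\[
\E\lim_{N\to\infty}\Delta_B(\ell,N)=0 .
\]
Taking a countable intersection over $B,\ell\in\N$, we obtain an event of probability 1 on which the first statement holds.

On this event, let $\mu$ and $\mu'$ be Gibbs measures for the same $\theta\in\Theta_B$. For every $N$, both are mixtures of the measures $\mu_N^{\theta,\tau}$. Hence $|\mu(A)-\mu'(A)|\le\Delta_B(\ell,N)$ for all $A\in\Fc_\ell$ and $N\ge\ell$. It follows that $\mu=\mu'$.\epf

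\section{Proof of Theorem~\ref{th:rate}}\label{sec:rate}

Under the assumptions of Theorem~\ref{th:rate}, conditions \eqref{eq:cond1} and \eqref{eq:cond2} hold with $c_d=d^{-1-a}$. For this sequence,
\[
\eps_M\le CM^{-a},\qquad \zeta_r\le Cr^{-a},\qquad \eta_N\le CN^{-a}.
\]
For large $N\in\D$, let $r$ and $m$ be the largest elements of $\D$ not exceeding $N^{a/2}$ and $N^{a^2/4}$, respectively. Since $a\le1/2$,
\[
m\zeta_r\le CN^{-a^2/4},\qquad n\eta_N\le CN^{a^2/4-a/2}\le CN^{-a^2/2}.
\]
In particular, \eqref{eq:scales} holds for large $N$.

The variable $V_*$ is a sum of independent terms, and $\E K_b^4\le c_b^4\le c_b^2$. By \eqref{eq:cut}, its variance is at most $Cm$. Chebyshev's inequality gives $\Pp\{V_*>\E V_*+m\}\le C/m$. So the first term on the right side of \eqref{eq:basic} is at most $e^{-m/C}+C/m$, and
\[
\E\Delta_B(r,N)\le CN^{-a^2/4}\ln N .
\]
Since $\delta<a^2/4$, the probabilities $\Pp\{\Delta_B(r,N)>(2N)^{-\delta}\}$ are summable over $N\in\D$. By the Borel--Cantelli lemma, with probability 1 only finitely many of these events occur.

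Now let $N'$ be any large integer, and choose $N\in\D$ with $N\le N'<2N$. Then $(N')^\delta\le r$, and monotonicity gives
\[
\Delta_B\big((N')^\delta,N'\big)\le\Delta_B(r,N)\le(2N)^{-\delta}\le(N')^{-\delta}.
\]
A countable intersection over $B\in\N$ finishes the proof.\epf

\section{Proofs of auxiliary lemmas}\label{sec:aux}

\bpf[Proof of Lemma~\ref{lm:decoupling}] Denote $\Phi(\theta)=\ln\nu_M^{\otimes2}(e^{\lambda F})$, and first fix $\theta\in\Theta_B$. Let $\rho$ be the measure obtained from $\nu_M^{\otimes2}$ by setting the couplings in $\Bc$ equal to 0. For $b=\{i,j\}$, put $\psi_b=\sigma_i\cdot\sigma_j+\sigma_i'\cdot\sigma_j'$, and let $U=\sum_{b\in\Bc}K_b\psi_b$. Jensen's inequality applied to the denominator gives
\[
e^{\Phi(\theta)}=\frac{\rho(e^{\lambda F+\beta U})}{\rho(e^{\beta U})}
\le\rho\big(e^{\lambda F+\beta(U-\rho(U))}\big)
\le\sum_{t\in\Tc}\rho\Big(\prod_{b\in\Bc}e^{K_bg_b^t}\Big),
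\]
where
\[
g_b^t=\lambda f_b^t+\beta\big(\psi_b-\rho(\psi_b)\big),\qquad |g_b^t|\le G:=4(\lambda+B).
\]
Neither $\rho$ nor $g_b^t$ depends on the couplings in $\Bc$.

For all real $y$,
\[
e^{y-y^2}\le1+y+y^2 .
\]
For $y\ge-1/2$, this follows from $\ln(1+y)\ge y-y^2$. For $y<-1/2$, the left side is less than $e^{-3/4}$ and the right side is at least $3/4$. Hence, by \eqref{eq:cond1}, for any number $g$ with $|g|\le G$,
\[
\E e^{K_bg-G^2K_b^2}\le\E e^{K_bg-K_b^2g^2}\le1+g^2\E K_b^2\le e^{G^2c_b^2}.
\]
We condition on the couplings outside $\Bc$ and use Fubini's theorem and independence to obtain
\begin{equation}
\label{eq:fixed_theta}
\E\exp\big(\Phi(\theta)-q-G^2(V+v)\big)\le1 .
\end{equation}

It remains to make the bound uniform in $\theta$. The exponent in the definition of $\nu_M^{\otimes2}$ is $2L_M$-Lipschitz in $\theta$, and $F$ is $4L_M^2$-Lipschitz at most. Therefore, $\Phi$ is $C\lambda L_M^2$-Lipschitz. Let $\Nc\subset\Theta_B$ be a nonrandom $(\lambda M^2)^{-1}$-net with $|\Nc|\le C(\lambda M^2)^{p+1}$, and set
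\[
\Xi=\ln\Big(1+\sum_{\theta\in\Nc}\exp\big(\Phi(\theta)-q-G^2(V+v)\big)\Big)+C\,\frac{L_M^2}{M^2}.
\]
Then $\Phi(\theta)\le q+G^2(V+v)+\Xi$ for all $\theta\in\Theta_B$, and $G^2\le C\lambda^2$. By Jensen's inequality and \eqref{eq:fixed_theta},
\[
\E\Xi\le\ln(1+|\Nc|)+C\le C\ln(\lambda M).
\]
\epf

\bpf[Proof of Lemma~\ref{lm:contraction}] Let $z=(\sigma,\sigma')$. For $t\in\{-1,1\}^m$, let $tz$ be obtained from $z$ by exchanging $\sigma_i$ and $\sigma_i'$ at all sites of the blocks $S_k$ with $t_k=-1$. These maps form a group. They act only on sites in $\Lambda_n\subset\Lambda_N$, and they preserve the measure $\chi^{\otimes\Lambda_N}\otimes\chi^{\otimes\Lambda_N}$. Let $w$ be the density of $\pi$ with respect to this measure. For bounded measurable $g$, averaging over the group gives
\begin{equation}
\label{eq:orbit}
\pi(g)=\pi(\bar g),\qquad\text{where}\quad\bar g(z)=\frac{\sum_tw(tz)g(tz)}{\sum_tw(tz)}.
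\end{equation}

Put $s_i=\sigma_i+\sigma_i'$ and $x_i=\sigma_i-\sigma_i'$. Then
\[
\sigma_i\cdot\sigma_j+\sigma_i'\cdot\sigma_j'=\tfrac12\,(s_i\cdot s_j+x_i\cdot x_j),
\]
and the field term depends only on $s$. The map $z\mapsto tz$ leaves $s$ unchanged, multiplies $x$ by $t_k$ on $S_k$, and leaves $x$ unchanged outside $\Lambda_n$. So, up to a factor independent of $t$, the weight $w(tz)$ equals
\begin{equation}
\label{eq:chain}
\exp\Big(\frac\beta2\sum_{k=0}^{m-1}D_kt_kt_{k+1}+y\,\frac\beta2\,\Gamma_t\Big)
\end{equation}
with $y=1$, where $D_k$ and $\Gamma_t$ are evaluated at $z$. For $y\in[0,1]$, let $\langle\cdot\rangle_y$ denote the average over $t$ with weights \eqref{eq:chain}.

Take $g(z)=\ONE_A(\sigma)-\ONE_A(\sigma')$. Since $A$ depends only on the spins in $S_0$, we have $g(tz)=t_0g(z)$. Thus \eqref{eq:orbit} implies
\[
\big|\mu_N^{\theta,\tau}(A)-\mu_N^{\theta,\tau'}(A)\big|=|\pi(g)|\le\pi\big(|\langle t_0\rangle_1|\big).
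\]
For $y=0$, the variables $t_kt_{k+1}$, $0\le k<m$, are independent with means $\tanh(\beta D_k/2)$. Their product is $t_0$, so $|\langle t_0\rangle_0|=\kappa$. The derivative of $\langle t_0\rangle_y$ in $y$ is the covariance of $t_0$ and $\beta\Gamma_t/2$, which is at most $\beta\Gamma/2$ in absolute value. Hence $|\langle t_0\rangle_1|\le\kappa+\beta\Gamma/2$.\epf

\bpf[Proof of Lemma~\ref{lm:coefficient}] The function
\[
F=\sum_{k=0}^{m-1}|D_k|=\max_{t\in\{-1,1\}^m}\sum_{k=0}^{m-1}t_kD_k
\]
is a $(2n,\Bc,m)$-test, where $\Bc$ is the set of bonds joining neighboring blocks. For this test, $V=V_*$, and $v\le Cm$ by \eqref{eq:cut}. Lemma~\ref{lm:decoupling} with $\lambda=1$ provides a random variable $\Xi\ge0$ with $\E\Xi\le C\ln n$ such that
\[
\ln\nu_{2n}^{\otimes2}(e^F)\le Y+\Xi,\qquad\text{where}\quad Y=C(m+V_*).
\]
We apply \eqref{eq:entropy_inequality} to the positive part $(F-Y)_+$. Since $e^{(F-Y)_+}\le1+e^{F-Y}$,
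\[
\pi\big((F-Y)_+\big)\le\Ent\big(\pi|_{\Lambda_{2n}}\,\big|\,\nu_{2n}^{\otimes2}\big)+\ln2+\Xi .
\]
By Lemma~\ref{lm:main} and \eqref{eq:scales}, $H_{2n}\le C\ln n$. Therefore,
\begin{equation}
\label{eq:excess}
\E\sup\pi\big((F-Y)_+\big)\le C\ln n .
\end{equation}

For $y\ge0$ we have $1-\tanh y\ge e^{-2y}$. Together with the convexity of the exponential, this gives
\[
\kappa\le\exp\Big(-\sum_{k=0}^{m-1}e^{-\beta|D_k|}\Big)\le\exp\big(-me^{-BF/m}\big).
\]
We use this bound when $F\le Y+m$, and the bound $\kappa\le1$ otherwise. In both cases,
\[
\kappa\le\exp\big(-me^{-B(1+Y/m)}\big)+\frac{(F-Y)_+}m .
\]
The first term depends only on the couplings, so the lemma follows from~\eqref{eq:excess}.\epf

\bpf[Proof of Lemma~\ref{lm:remainder}] We split $\Lambda_{2n}^c$ into the sets $R_M$, $4n\le M\le N$, and $\Lambda_N^c$. By \eqref{eq:Gamma},
\begin{equation}
\label{eq:split}
\Gamma\le F_0+\sum_{4n\le M\le N}F_M+4\sum_{i\in\Lambda_n,\ j\notin\Lambda_N}|K_{ij}|,
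\end{equation}
where
\[
F_0=\max_t\Big|\sum_{\substack{0\le k<l\le m\\ l\ge k+2}}t_kt_l\,D(S_k,S_l)\Big|,\qquad
F_M=\sum_{k=0}^{m-1}|D(S_k,R_M)| .
\]
By \eqref{eq:outer} and \eqref{eq:scales}, the last term in \eqref{eq:split} has expectation at most $Cn\eta_N\le C\sqrt{n\eta_N}$.

The function $F_0$ is a test in $\Lambda_{2n}$ with $q=m+1$. Each of its bonds has an endpoint in $\Lambda_n$ and length greater than $r$. Grouping the lengths $d$ into the intervals $(M/4,M/2]$ and using the monotonicity of $(c_d)$, we find
\[
v\le2(2n+1)\sum_{d>r}c_d^2\le Cm\sum_{M\ge4r}\frac rM\,\eps_M^2\le Cm\zeta_r^2 .
\]
Also, $\zeta_r\le C$ by \eqref{eq:summable}, and $\ln(2n)+H_{2n}\le Cm$ by Lemma~\ref{lm:main} and \eqref{eq:scales}. Lemma~\ref{lm:energy_by_entropy} now gives
\begin{equation}
\label{eq:near}
\E\sup\pi(F_0)\le Cm\zeta_r .
\end{equation}

The function $F_M$ is a test in $\Lambda_M$ with $q=m$, and its $v$ is bounded in \eqref{eq:ring}. By Lemmas~\ref{lm:main} and~\ref{lm:energy_by_entropy},
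\[
\E\sup\pi(F_M)\le C\eps_M\sqrt{\frac nM\,(m+\ln M+M\eta_N)} .
\]
Since $\ln M\le m+\ln(M/n)\le2m\,(M/n)^{1/2}$ and $n=mr$, we obtain
\begin{equation}
\label{eq:far}
\E\sup\pi(F_M)\le C\eps_M\Big(m^{3/4}\Big(\frac rM\Big)^{1/4}+\sqrt{n\eta_N}\Big).
\end{equation}
By \eqref{eq:summable}, the sum of the right sides of \eqref{eq:far} over $M\ge4n$ is at most $C(m\zeta_r+\sqrt{n\eta_N})$. Combining this with \eqref{eq:split} and \eqref{eq:near} proves the lemma.\epf

\begin{thebibliography}{CasOT82}

\bibitem[BK10]{BK}
Y.~Bakhtin and K.~Khanin.
Localization and Perron--Frobenius theory for directed polymers.
{\em Mosc. Math. J.}, 10:667--686, 2010.

\bibitem[BLP79]{BLP}
J.~Bricmont, J.~L. Lebowitz, and C.-E. Pfister.
On the equivalence of boundary conditions.
{\em J. Stat. Phys.}, 21:573--582, 1979.

\bibitem[COvE87]{COE}
M.~Campanino, E.~Olivieri, and A.~C.~D. van Enter.
One dimensional spin glasses with potential decay $1/r^{1+\eps}$. Absence of phase transitions and cluster properties.
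{\em Comm. Math. Phys.}, 108:241--255, 1987.

\bibitem[COT82]{COT}
M.~Cassandro, E.~Olivieri, and B.~Tirozzi.
Infinite differentiability for one-dimensional spin system with long range random interaction.
{\em Comm. Math. Phys.}, 87:229--252, 1982.

\bibitem[Del09]{Delyon}
B.~Delyon.
Exponential inequalities for sums of weakly dependent variables.
{\em Electron. J. Probab.}, 14:752--779, 2009.

\bibitem[Dys69]{Dyson}
F.~J. Dyson.
Existence of a phase-transition in a one-dimensional Ising ferromagnet.
{\em Comm. Math. Phys.}, 12:91--107, 1969.

\bibitem[FZ87]{FZ}
J.~Fr\"ohlich and B.~Zegarlinski.
The high-temperature phase of long-range spin glasses.
{\em Comm. Math. Phys.}, 110:121--155, 1987.

\bibitem[GNS93]{GNS}
A.~Gandolfi, C.~M. Newman, and D.~L. Stein.
Exotic states in long-range spin glasses.
{\em Comm. Math. Phys.}, 157:371--387, 1993.

\bibitem[KAS83]{KAS}
G.~Kotliar, P.~W. Anderson, and D.~L. Stein.
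One-dimensional spin-glass model with long-range random interactions.
{\em Phys. Rev. B}, 27:602--605, 1983.

\bibitem[Kha80]{Khanin}
K.~M. Khanin.
Absence of phase transitions in one-dimensional long-range spin systems with random Hamiltonian.
{\em Theoret. and Math. Phys.}, 43:445--449, 1980.

\bibitem[Rue68]{Ruelle}
D.~Ruelle.
Statistical mechanics of a one-dimensional lattice gas.
{\em Comm. Math. Phys.}, 9:267--278, 1968.

\bibitem[Sen81]{Seneta}
E.~Seneta.
{\em Non-negative Matrices and Markov Chains}.
Springer, New York, second edition, 1981.

\bibitem[vdB93]{vdB}
J.~van den Berg.
A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet.
{\em Comm. Math. Phys.}, 152:161--166, 1993.

\bibitem[vEvH85]{EH}
A.~C.~D. van Enter and J.~L. van Hemmen.
Absence of phase transitions in certain one-dimensional long-range random systems.
{\em J. Stat. Phys.}, 39:1--13, 1985.

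\end{thebibliography}

\end{document}
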